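\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\U}{\mathbb{U}}

\begin{document}

\title{Connected components of rigid subanalytic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the connected components, for Berkovich's topology, of the rigid subanalytic sets of Lipshitz and Robinson over an algebraically closed non-archimedean field. We prove the analog of Gabrielov's finiteness theorem: the number of components is finite, and it is bounded in subanalytic families. We show that the components are again subanalytic if the residue characteristic is zero, and that over a spherically complete field this condition is also necessary. Over $\Cp$, we construct a subanalytic family of curves for which the locus of connected fibers is not subanalytic.
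\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field which is complete for a non-trivial non-archimedean absolute value. Lipshitz \cite{Li} and Lipshitz and Robinson \cite{LR} developed a theory of subanalytic subsets of $K^n$. It is based on the rings $S_{m,n}$ of separated power series, whose elements are bounded analytic functions on the product of a closed and an open unit polydisc. As in the real theory, subanalytic sets are stable under Boolean operations and projections.

A bounded real subanalytic set has finitely many connected components, each of them is subanalytic, and by a theorem of Gabrielov their number is bounded in bounded subanalytic families, cf.\ \cite{Ga} and \cite{BM}. The field $K$ is totally disconnected, but a subanalytic set $X\subseteq K^n$ determines a subset $X^\an$ of Berkovich's affine space, and one may ask whether the same three statements hold for $X^\an$. This article shows that the two finiteness statements always hold, whereas the subanalyticity of the components depends on the residue characteristic.

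\begin{thm}[Section \ref{finsec}]\label{thmA}
Let $X\subseteq K^m\times K^n$ be subanalytic. There is an integer $N$ such that for every $t\in K^m$, the space $X_t^\an$ has at most $N$ connected components.
\end{thm}

We call a subset of $\A^{n,\an}$ subanalytic if it is of the form $X^\an$.

\begin{thm}[Sections \ref{zerosec} and \ref{splitsec}]\label{thmB}
Let $p$ be the residue characteristic of $K$.
\begin{enumerate}
\item If $p=0$, then for every subanalytic set $X$, the connected components of $X^\an$ are subanalytic.
\item If $p>0$ and if $K$ is spherically complete, then there is a subanalytic set $X\subseteq K^2$ such that $X^\an$ is the disjoint union of $p$ open discs, while $\emptyset$ and $X^\an$ are its only open and closed subanalytic subsets.
\end{enumerate}
\end{thm}

The set in (ii) is the covering of the open unit disc defined by an equation
\[
z^p-z\,=\,-hx+t\sum_{k\geq1}\varepsilon_kx^{p^k}\;,\qquad \varepsilon_k\in\{0,1\}\;.
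\]
It splits when $h$ lies in the intersection of a certain nested sequence of balls. Its sheets are then graphs of bounded power series whose coefficients are too irregular for a subanalytic function. When the intersection is empty, the same equation yields a different failure of tameness.

\begin{thm}[Section \ref{famsec}]\label{thmC}
Let $K$ have positive residue characteristic and a countable dense subset, for instance $K=\Cp$. There is a subanalytic set $X\subseteq K^2\times K^2$ such that the set of all $y\in K^2$ for which $X_y^\an$ has more than one connected component is not subanalytic.
\end{thm}

For semi-algebraic sets, finiteness and semi-algebraicity of the components are due to Ducros \cite{Du}, and Hrushovski and Loeser \cite{HL} proved much stronger statements on homotopy types in families. Poineau \cite{Po} studied the components of the loci $|f|\geq\varepsilon$ in an affinoid space as $\varepsilon$ varies. The work closest to ours is that of Martin \cite{Ma1}, \cite{Ma2}, who considered overconvergent subanalytic sets and the case of a discretely valued ground field. In the latter case the rings of bounded functions have excellent noetherian models, and a theorem of de Jong \cite{dJ} allows one to read off connected components from idempotents. In Section \ref{compsec} we deduce from our example that de Jong's theorem does not extend to rings of separated power series.

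Our positive results therefore use a different method, namely induction on the number of variables. They rest on the model theory of \cite{Li}, \cite{LR1}, \cite{LR} and \cite{CL}, which we recall in Theorem \ref{modelthm}. The parameter $h$ in our example is a variant of Abhyankar's generalized power series $\sum_k t^{1/p^k}$, cf.\ \cite{Ab}. We do not decide whether the components of an individual subanalytic set over $\Cp$ are subanalytic.

\tableofcontents

\section{Rigid subanalytic sets}

For a valued field $F$, we write $F^\circ$, $F^{\circ\circ}$ and $\tilde F$ for the valuation ring, its maximal ideal and the residue field. By a \emph{complete extension} of $K$ we mean an algebraically closed extension which is complete for a real-valued absolute value extending that of $K$.

\subsection{Separated power series}

We fix the valuation ring $E$ of a complete discretely valued subfield of $K$. Given a null sequence $(a_i)$ in $K^\circ$, we localize $E[a_0,a_1,\ldots]$ at its elements of absolute value $1$ and take the closure in $K^\circ$. Let $\fB$ be the family of rings obtained in this way; it is directed, and its union is $K^\circ$. Following \cite{LR}, we set
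\[
S_{m,n}\,=\,K\otimes_{K^\circ}\varinjlim_{B\in\fB}B\langle\xi_1,\ldots,\xi_m\rangle[[\rho_1,\ldots,\rho_n]]\;.
\]
These series converge on $(F^\circ)^m\times(F^{\circ\circ})^n$ for every complete real-valued field $F$ over $K$. The following properties of $\fB$ are well known.

\begin{lem}\label{Blem}
Let $B\in\fB$.
\begin{enumerate}
\item For $\varepsilon>0$, only finitely many real numbers $\geq\varepsilon$ are absolute values of elements of $B$.
\item For $c\in K$, the set $cB\cap K^\circ$ is contained in some $B'\in\fB$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $(a_i)$ define $B$, and for $\varepsilon\leq1$ set $\mathfrak b_\varepsilon=\{b\in B\,;\,|b|<\varepsilon\}$. The local ring $B/\mathfrak b_\varepsilon$ is a quotient of a localization of some $E[a_0,\ldots,a_N]$, and its maximal ideal consists of nilpotent elements. Hence it has finite length. Considering the chain of ideals $\{|b|\leq r\}$, we obtain (i).

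Let $\mathfrak c=\{b\in B\,;\,|cb|\leq1\}$. The successive quotients of the filtration $\mathfrak c\supseteq\mathfrak c\cap\mathfrak b_1\supseteq\mathfrak c\cap\mathfrak b_{1/2}\supseteq\mathfrak c\cap\mathfrak b_{1/3}\supseteq\cdots$ have finite length. Lifting finite systems of generators, we obtain a null sequence $(b_i)$ in $\mathfrak c$ such that every element of $\mathfrak c$ is a convergent $B$-linear combination of the $b_i$. The ring $B'$ defined by the $a_i$ and the $cb_i$ satisfies (ii).
\end{proof}

\subsection{Definable sets}

We regard $K$ as a structure in the language consisting of the ring operations, inversion (with $0^{-1}=0$), the relation $|x|\leq|y|$, and a function symbol for each element of each $S_{m,n}$, interpreted as zero outside $(K^\circ)^m\times(K^{\circ\circ})^n$. In particular, all elements of $K=S_{0,0}$ are constants. A subset of $K^n$, or a map between such subsets, is \emph{subanalytic} if it is definable. For a subanalytic set $X$ and an elementary extension $L$ of $K$, we write $X(L)$ for the set defined by the same formula.

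We fix an elementary extension $\U$ of $K$ which is saturated in a cardinal exceeding the size of the language. If subanalytic sets $X_i$ are such that the $X_i(\U)$ cover $X(\U)$, then finitely many of them cover $X$; we refer to this as \emph{compactness}. A subfield $F\subseteq\U$ is called \emph{analytic} if it is closed under all function symbols. The analytic subfield generated by $F$ and a tuple $a$ is denoted by $F\langle a\rangle$; it consists of the values of terms at $a$ and at elements of $F$.

A \emph{ball} is the whole line or a set of the form $\{|z-c|\leq|d|\}$ or $\{|z-c|<|d|\}$. A \emph{Swiss cheese} is a nonempty set obtained by removing finitely many balls from a ball. We use the following known results.

\begin{thm}\label{modelthm}
Let $F\subseteq\U$ be an analytic subfield.
\begin{enumerate}
\item The structure $K$ eliminates quantifiers, and every complete extension of $K$ is an elementary extension.
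\item The field $F$ is henselian. Its algebraic closure $F^\alg$ is an elementary substructure of $\U$, and every field automorphism of $F^\alg$ over $F$ is an automorphism of this structure.
\item In an elementary extension of $K$, every subset of the line which is definable with parameters is a finite union of Swiss cheeses.
\item If $F$ is algebraically closed and $x\in\U$, then $F\langle x\rangle$ and $F(x)$ have the same value group and the same residue field.
\end{enumerate}
\end{thm}

Statement (i) is due to Lipshitz and to Lipshitz and Robinson, cf.\ \cite{Li} and \cite{LR}. The integral separated power series form a Weierstrass system in the sense of \cite{CL} 4.4, and (i) and (ii) are contained in \cite{CL} 4.5, in particular in Theorems 4.5.11 and 4.5.15. Statement (iii) is the main result of \cite{LR1}. Statement (iv) is a form of \cite{CL} Theorem 5.5.3, by which a term in one variable over $F$ is piecewise the product of a rational function and a unit taking finitely many values modulo $1+F^{\circ\circ}$; by (ii), this description remains valid in $\U$.

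\begin{lem}\label{termlem}
Let $f\colon X\to K$ be subanalytic. There are a power $q$ of the characteristic exponent of $K$ and a finite subanalytic partition of $X$ such that $f^q$ is given by a term on each piece.
\end{lem}
\begin{proof}
Let $a\in X(\U)$. By Theorem \ref{modelthm} (ii), $f(a)$ lies in $K\langle a\rangle^\alg$ and is fixed by all automorphisms over $K\langle a\rangle$. Hence $f(a)^q=\tau(a)$ for some $q$ and some term $\tau$. We conclude by compactness, passing to a common $q$.
\end{proof}

\subsection{The Berkovich space of a subanalytic set}\label{berksec}

Let $\A^{n,\an}$ be the analytic affine space over $K$, cf.\ \cite{Be1}. If $L$ is a complete extension of $K$, every $a\in L^n$ has an image $x\in\A^{n,\an}$, and the closure of $K(a)$ in $L$ is the completed residue field $\cH(x)$.

\begin{defi}
For a subanalytic set $X\subseteq K^n$, we let $X^\an\subseteq\A^{n,\an}$ be the union of the images of the sets $X(L)$, where $L$ varies over the complete extensions of $K$. It carries the subspace topology.
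\end{defi}

Terms can be evaluated within $\cH(x)$. By quantifier elimination, the condition $a\in X(L)$ thus depends only on $x$. It follows from Theorem \ref{modelthm} (i) that $X\mapsto X^\an$ commutes with Boolean operations and coordinate projections, and that $X^\an\cap K^n=X$.

Let $X\subseteq K^m\times K^n$ be subanalytic, let $y\in\A^{m,\an}$, let $L$ be a completed algebraic closure of $\cH(y)$, and let $b\in L^m$ be the tautological point. The fiber of $X^\an$ over $y$ is then the continuous image of the set $X_b^\an\subseteq\A_L^{n,\an}$, defined as above by means of the complete extensions of $L$. These are elementary extensions of $L$, so any description of $X_b(L)$ by a formula remains valid for $X_b^\an$. We note that the Berkovich space of a Swiss cheese is connected: the analytic line is a tree, cf.\ \cite{Be1} 4.2, in which balls and their complements are convex.

\begin{lem}\label{contlem}
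A subanalytic map $f\colon X\to K^m$ induces a map $f^\an\colon X^\an\to\A^{m,\an}$ with image $f(X)^\an$. There is a finite subanalytic partition $(X_i)$ of $X$ such that $f^\an$ is continuous on each $X_i^\an$.
\end{lem}
\begin{proof}
If $q$ is a power of the characteristic exponent, raising all coordinates to the $q$-th power is a homeomorphism of $\A^{m,\an}$. By Lemma \ref{termlem}, we may thus assume that $f$ is given by terms. Then $f^\an$ is well-defined, and its image is as stated by Theorem \ref{modelthm} (i).

Let $\tau_1,\ldots,\tau_N$ list the coordinates and then all other subterms, in such a way that each of the latter arises from earlier ones by applying a single symbol. We partition $X$ according to whether, in each step, the arguments lie in the natural domain of that symbol. On each piece, $(\tau_1,\ldots,\tau_{j+1})$ is the composition of $(\tau_1,\ldots,\tau_j)$ with a map $w\mapsto(w,g(w))$, where $g$ is either zero or an analytic function on an analytic domain of $\A^{j,\an}$ containing the image. Continuity follows by induction on $j$.
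\end{proof}

\begin{lem}\label{toplem}
Let $\pi\colon S\to T$ be a continuous map which is open and closed, and let $C\subseteq T$ be connected. If some point of $C$ has at most $e$ preimages, then $\pi^{-1}(C)$ has at most $e$ connected components.
\end{lem}
\begin{proof}
The map $\pi^{-1}(C)\to C$ is again open and closed, so every nonempty open and closed subset of $\pi^{-1}(C)$ maps onto $C$. Hence there are at most $e$ pairwise disjoint such subsets.
\end{proof}

Finite flat morphisms of analytic spaces are closed, and they are open by \cite{Be2} 3.2.7. This has the following subanalytic version.

\begin{lem}\label{rootlem}
Let $Y\subseteq K^n$ and $c\colon Y\to K^e$ be subanalytic, and assume that $y\mapsto(y,c(y))$ induces a continuous map on $Y^\an$. Let
\[
X\,=\,\{(y,z)\in Y\times K\,;\,z^e+c_1(y)z^{e-1}+\cdots+c_e(y)=0\}\;.
\]
Then $X^\an\to Y^\an$ is open and closed, and its fibers have at most $e$ elements.
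\end{lem}
\begin{proof}
Let $\Gamma$ be the graph of $c$; by assumption, $\Gamma^\an\to Y^\an$ is a homeomorphism. Let $\pi$ be the finite flat covering of degree $e$ of $\A^{n+e,\an}$ defined by the universal monic polynomial. Then $\pi^{-1}(\Gamma^\an)\to Y^\an$ has the asserted properties. It factors through a continuous surjection $\pi^{-1}(\Gamma^\an)\to X^\an$, so $X^\an\to Y^\an$ has them as well.
\end{proof}

\section{Connected components}

\subsection{The finiteness theorem}\label{finsec}

We first show that a subanalytic family of subsets of the line has a finite multisection which meets every connected piece of every fiber.

\begin{lem}\label{multilem}
Let $X\subseteq K^l\times K$ be subanalytic. There is a subanalytic subset $X'\subseteq X$ whose fibers over $K^l$ are finite of bounded cardinality, such that for every complete extension $L$ and every $b\in L^l$, the set $X_b(L)$ is a finite union of Swiss cheeses each of which meets $X'_b(L)$.
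\end{lem}
\begin{proof}
Let $b\in\U^l$ and $F=K\langle b\rangle$. By Theorem \ref{modelthm} (ii) and (iii), $X_b(F^\alg)$ is a finite union of Swiss cheeses. We choose a point in each of them, and a monic polynomial over $F$ vanishing at these points. It is of the form $Q(b,Z)$, where $Q$ is monic in $Z$ and has terms as coefficients. For a suitable $N$, the tuple $b$ thus satisfies the following first-order condition: $X_b$ is a union of at most $N$ Swiss cheeses with at most $N$ holes, each containing a root of $Q(b,Z)$.

By compactness, finitely many pairs $(N,Q)$ suffice for all $b$. We let $X'$ be the locus in $X$ where the product of these polynomials vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We argue by induction on $n$, the case $n=0$ being trivial. We set $l=m+n-1$, view $X$ as a subset of $K^l\times K$ and choose $X'$ as in Lemma \ref{multilem}.

Let $t\in K^m$. By the description of fibers in Section \ref{berksec}, every point of $X_t^\an$ lies in the image of the Berkovich space of a Swiss cheese, this image being contained in $X_t^\an$ and meeting $(X'_t)^\an$. Hence every connected component of $X_t^\an$ meets $(X'_t)^\an$, and it suffices to prove the theorem for $X'$.

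We partition the image of $X'$ in $K^l$ into finitely many subanalytic sets $Y_j$ on which the cardinality $e_j$ of $X'_y$ is constant. The coefficients of $\prod_{z\in X'_y}(Z-z)$ define a subanalytic map $c\colon Y_j\to K^{e_j}$. After refining the partition by Lemma \ref{contlem}, we may assume that Lemma \ref{rootlem} applies to the part of $X'$ over each $Y_j$. Applying Lemma \ref{toplem} to the connected components of $Y_{j,t}^\an\subseteq Y_j^\an$, we obtain
\[
\#\pi_0\bigl((X'_t)^\an\bigr)\,\leq\,\sum_je_j\cdot\#\pi_0(Y_{j,t}^\an)\;.
\]
Since $Y_j\subseteq K^m\times K^{n-1}$, the right hand side is bounded independently of $t$ by the induction hypothesis.
\end{proof}

\subsection{Residue characteristic zero}\label{zerosec}

\begin{defi}
A tuple $a\in\U^n$ is called \emph{good} if every subanalytic set $X$ with $a\in X(\U)$ has a subanalytic subset $Y$ such that $a\in Y(\U)$ and such that $Y^\an$ is connected.
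\end{defi}

\begin{lem}\label{goodlem}
If $b$ is good, then every finite tuple $a$ in $K\langle b\rangle$ is good.
\end{lem}
\begin{proof}
Write $a=\tau(b)$ for a tuple of terms $\tau$, and let $a\in X(\U)$. By Lemma \ref{contlem} and since $b$ is good, there is a subanalytic set $Y\subseteq\tau^{-1}(X)$ with $b\in Y(\U)$ such that $Y^\an$ is connected and $\tau^\an$ is continuous on $Y^\an$. Then $\tau(Y)$ has the required properties.
\end{proof}

For the rest of Section \ref{zerosec}, we assume that $\tilde K$ has characteristic zero. This hypothesis is used only in the next lemma, through the fact that henselian fields of residue characteristic zero are defectless.

\begin{lem}\label{structlem}
Let $F\subseteq\U$ be an algebraically closed analytic subfield, let $x\in\U\setminus F$, and let $u$ be a finite tuple in $F\langle x\rangle^\alg$. There are $w,z\in\U$ and $G\in F^\circ[W,Z]$, monic in $Z$, such that $G(w,z)=0$, such that $G(w,Z)$ is irreducible over $F\langle w\rangle$, such that $u$ lies in $F\langle w,z\rangle$, and such that one of the following holds:
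\begin{enumerate}
\item $G=Z$;
\item $|w|=1$, the residue $\tilde w$ is transcendental over $\tilde F$, and the reduction $\tilde G\in\tilde F[W,Z]$ is irreducible.
\end{enumerate}
\end{lem}
\begin{proof}
By Theorem \ref{modelthm}, $M=F\langle x\rangle$ is henselian and has the same value group and residue field as $F(x)$. Since $F$ is algebraically closed, there are three possibilities.

If $F(x)/F$ is immediate, then $M$ is algebraically closed. We are in case (i), with $w=x$.

If $|x-c|\notin|F|$ for some $c\in F$, then $M$ has residue field $\tilde F$, and its value group is generated by $|F^\times|$ and $|x-c|$. Hence $M^\alg$ is generated by the roots of $x-c$. We are in case (i), with $w$ a root of $x-c$ of suitable order.

In the remaining case, there are $c,d\in F$ such that $w=(x-c)/d$ has absolute value $1$ and transcendental residue. Then $M=F\langle w\rangle$ has divisible value group and residue field $\tilde F(\tilde w)$, so $M(u)/M$ is unramified. We choose a primitive element of the residue extension which is integral over $\tilde F[\tilde w]$, and we lift its minimal polynomial $\tilde G$ to a polynomial $G\in F^\circ[W,Z]$ which is monic in $Z$. By Hensel's Lemma, $G(w,Z)$ has a root $z$ generating $M(u)$ over $M$, and we are in case (ii).
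\end{proof}

\begin{prop}\label{goodprop}
All finite tuples in $\U$ are good.
\end{prop}
\begin{proof}
We show by induction on $n$ that for $a\in\U^n$, every finite tuple $u$ in $K\langle a\rangle^\alg$ is good. For $n=0$, the tuple $u$ lies in $K$, and we use the set $\{u\}$. For $n>0$, we write $a=(a',x)$ and set $F=K\langle a'\rangle^\alg$. All finite tuples in $F$ are good, so we may assume that $x\notin F$. Let $w$, $z$ and $G$ be as in Lemma \ref{structlem}. Then $u$ lies in $K\langle b,w,z\rangle$ for some finite tuple $b$ in $F$, and by Lemma \ref{goodlem} it suffices to show that $(b,w,z)$ is good.

Let $(b,w,z)\in X(\U)$. Consider the set of all $w'\in\U$ such that $(b,w',z')\in X(\U)$ for \emph{every} root $z'$ of $G(w',Z)$. It is definable over $F$. It contains $w$, by Theorem \ref{modelthm} (ii), because the roots of $G(w,Z)$ are conjugate over $F\langle w\rangle$. Hence it contains a Swiss cheese $C$ with parameters in $F$ such that $w\in C$. In case (ii), a ball over $F$ contains $w$ if and only if it contains the closed unit ball, and otherwise it meets at most one residue class. After shrinking $C$, we may therefore assume in that case that
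\[
C\,=\,\{\,|W|\leq1,\ |W-\alpha_1|=\cdots=|W-\alpha_s|=1\,\}\;,\qquad\alpha_i\in F^\circ\;.
\]
We choose $w_0\in C(F)$ and a root $z_0\in F$ of $G(w_0,Z)$. Let $b'$ be the tuple consisting of $b$, $w_0$, $z_0$, the parameters of $C$ and the non-leading coefficients of $G$.

Replacing $b'$ by a variable tuple $y$, we obtain objects $b_y$, $w_{0,y}$, $z_{0,y}$, $C_y$ and $G_y$, and we set
\[
T_y\,=\,\{(W,Z)\,;\,W\in C_y,\ G_y(W,Z)=0\}\;.
\]
The following conditions on $y$ are first-order and hold for $y=b'$: the point $(w_{0,y},z_{0,y})$ lies in $T_y$; we have $\{b_y\}\times T_y\subseteq X$; and, in case (ii), the $\alpha_{i,y}$ and the coefficients of $G_y$ are integral, and the reduction of $G_y$ is irreducible. Since $b'$ is good, there is a subanalytic set $Y$ on which these conditions hold, such that $b'\in Y(\U)$ and such that $Y^\an$ is connected.

Let $T$ be the total space of the family $(T_y)_{y\in Y}$. We claim that the fibers of $T^\an\to Y^\an$ are connected. It suffices to see that $T_y^\an$ is connected for $y\in Y(L)$, where $L$ is a complete extension. In case (i), $T_y$ is a Swiss cheese. In case (ii), $T_y^\an$ is the preimage of the connected set $C_y^\an$ under a finite flat covering of the line. This set contains the Gauss point, which has a single preimage since $\tilde G_y$ is irreducible over $\tilde L(W)$. The claim thus follows from Lemma \ref{toplem}.

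The linear map $y\mapsto(y,w_{0,y},z_{0,y})$ induces a continuous section of $T^\an\to Y^\an$. Hence $T^\an$ is connected. The image of $T$ under the coordinate projection $(y,W,Z)\mapsto(b_y,W,Z)$ is therefore a subanalytic subset of $X$ with connected Berkovich space, and its set of $\U$-points contains $(b,w,z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB} (i)]
By Proposition \ref{goodprop} and by compactness, $X$ is a finite union of subanalytic sets $Y_j$ such that $Y_j^\an$ is connected. Every connected component of $X^\an$ is the union of some of the $Y_j^\an$.
\end{proof}

\subsection{Positive residue characteristic}

\subsubsection{Germs at the boundary of the open disc}

We begin with a necessary condition for a bounded function to be subanalytic. It holds in every characteristic.

For $B\in\fB$, let $\cR_B$ be the set of Laurent series $\sum_{i\in\mathbb Z}a_ix^i$ with coefficients in $B$ which converge on some annulus $r<|x|<1$. Since $B$ is closed, $\cR_B$ is a ring, and it has the following property:
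\begin{itemize}
\item[$(*)$] If a sequence in $\cR_B$ is defined on a common annulus $r<|x|<1$ and converges uniformly on all closed subannuli, then its limit lies in $\cR_B$.
\end{itemize}
Let $\cR$ be the union of the sets $c\,\cR_B$, for $c\in K$ and $B\in\fB$. It is a $K$-algebra containing $S_{0,1}$, analogous to the bounded Robba ring. We say that a statement holds \emph{near the boundary} if it holds on some annulus $r<|x|<1$.

\begin{lem}\label{germlem}
The ring $\cR$ is a field, and every term in one variable agrees near the boundary with an element of $\cR$.
\end{lem}
\begin{proof}
Let $g=\sum a_ix^i\in\cR$ be nonzero. By Lemma \ref{Blem} (i), the supremum of the $|a_i|$ is attained. Since $a_i\to0$ for $i\to-\infty$, there is a least index $d$ where it is attained. By Lemma \ref{Blem} (ii), we have
\[
g\,=\,a_dx^d(1-v)\;,\qquad v=\sum_{i\neq0}v_ix^i\in\cR_B
\]
for some $B$, where $|v_i|<1$ for $i<0$. If $v$ converges at radius $r_0$, then $|v_i|r_0^i<1$ for almost all $i<0$. Hence for $r<1$ close to $1$, we have $|v_i|r^i<1$ for all $i\neq0$. On each closed subannulus near the boundary, $|v|$ is therefore bounded by a constant less than $1$. By $(*)$, we have $\sum_{j\geq0}v^j\in\cR_B$. Thus $g$ is invertible in $\cR$, and
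\[
|g(x)|\,=\,|a_d|\,|x|^d
\]
near the boundary. In particular, one of the conditions $|g|<1$, $|g|=1$, $|g|>1$ holds identically near the boundary. In the first two cases we have $|a_d|\leq1$, so that $g\in\cR_{B'}$ for some $B'\in\fB$.

We now argue by induction on terms. The ring operations and inversion have been dealt with. Let $f\in S_{m,n}$ and $g_1,\ldots,g_{m+n}\in\cR$. Near the boundary, the values of $(g_j)$ either all lie outside the domain of $f$, in which case the composite is zero, or they all lie inside. In the latter case, after scaling $f$, we may assume that the coefficients of $f$ and of the $g_j$ lie in a common ring $B\in\fB$. On each closed subannulus near the boundary, the last $n$ arguments are bounded by a constant less than $1$, so the series $f(g_1,\ldots,g_{m+n})$ converges uniformly. Its partial sums lie in $\cR_B$, and so does its sum, by $(*)$.
\end{proof}

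Let us say that a series $\sum a_ix^i$ has \emph{discrete coefficients} if for each $\varepsilon>0$, the $|a_i|$ take only finitely many values $\geq\varepsilon$. By Lemma \ref{Blem} (i), all elements of $\cR$ have this property.

\begin{prop}\label{discprop}
Let $g\in K[[x]]$ have bounded coefficients. If the function $g\colon K^{\circ\circ}\to K$ is subanalytic, then $g$ has discrete coefficients.
\end{prop}
\begin{proof}
By Lemmas \ref{termlem} and \ref{germlem}, there are a power $q$ of the characteristic exponent and elements $g_1,\ldots,g_s\in\cR$ such that at each point near the boundary, $g^q$ agrees with one of the $g_j$. A circle $|x|=r$ with $r\in|K^\times|$ is infinite, and a nonzero Laurent series converging on it has only finitely many zeros there. Hence $g^q=g_j$ for some $j$. The nonzero coefficients of $g^q$ are the $q$-th powers of those of $g$, and the claim follows.
\end{proof}

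\subsubsection{A split covering}\label{splitsec}

From now on, $\tilde K$ has characteristic $p>0$; the characteristic of $K$ may be $0$ or $p$. We choose $t\in K$ with $|t|>1$ and $|pt|<1$, and we set $\theta=|t|^{1/p}$. Let $\varepsilon=(\varepsilon_k)_{k\geq1}$ be a sequence in $\{0,1\}$. For $h\in K$, we consider the polynomial
\[
P_h(Z)\,=\,Z^p-Z+hx-t\sum_{k\geq1}\varepsilon_kx^{p^k}\;\in\;S_{0,1}[Z]
\]
and the sequence given by
\[
h_0=h\;,\qquad h_k=h_{k-1}^p-t\varepsilon_k\quad(k\geq1)\;.
\]
Let $D_n=D_n(\varepsilon)$ be the set of all $h$ such that $|h_k|\leq\theta$ for $0\leq k\leq n$, and let $D_\infty$ be the intersection of the $D_n$.

\begin{lem}\label{balllem}
The set $D_n$ is a closed ball of radius $\theta^{1/p^n}$.
\end{lem}
\begin{proof}
We argue by induction on $n$, for all $\varepsilon$ at once; the case $n=0$ is trivial. If $\varepsilon'$ denotes the shifted sequence, then
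\[
D_n(\varepsilon)\,=\,\{h\,;\,|h|\leq\theta,\ h^p-t\varepsilon_1\in D_{n-1}(\varepsilon')\}\;.
\]
Let $c$ be a center of $D_{n-1}(\varepsilon')$ and let $r$ be its radius, so that $|c|\leq\theta$ and $1<r\leq\theta$. We choose $b$ with $b^p=c+t\varepsilon_1$; then $|b|\leq\theta$. For $|h|\leq\theta$, we have
\[
|h^p-b^p-(h-b)^p|\,\leq\,|pt|\,<\,1\;.
\]
Hence $|h^p-b^p|\leq r$ if and only if $|h-b|\leq r^{1/p}$.
\end{proof}

\begin{lem}\label{splitlem}
Let $h\in D_\infty$, and set $H=\sum_{k\geq0}h_kx^{p^k}$. Then
\[
P_h(H+W)\,\equiv\,W^p-W\mod pt\,K^\circ[[x]][W]\;.
\]
Moreover, $P_h=\prod_{i=0}^{p-1}(Z-H_i)$ for series $H_i\in K[[x]]$ such that $H_i-H-i$ has Gauss norm less than $1$.
\end{lem}
\begin{proof}
The series $H$ has Gauss norm at most $\theta$. Each mixed term in the multinomial expansion of $(H+W)^p$ thus has a coefficient of absolute value at most $|p|\theta^p=|pt|$. Modulo these terms,
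\[
(H+W)^p-(H+W)\,\equiv\,W^p-W-h_0x+\sum_{k\geq1}(h_{k-1}^p-h_k)x^{p^k}\;,
\]
which proves the congruence. Let us choose $\varpi\in K^\times$ with $|pt|\leq|\varpi|<1$. The ring $K^\circ[[x]]$ is $\varpi$-adically complete, and modulo $\varpi$ we have $W^p-W=\prod_{i=0}^{p-1}(W-i)$. The second statement follows from Hensel's Lemma.
\end{proof}

We call $\varepsilon$ \emph{sparse} if it contains infinitely many ones and arbitrarily long runs of zeros.

\begin{lem}\label{sumlem}
Let $\varepsilon$ be sparse, let $h\in D_\infty$, and let $I$ be a nonempty proper subset of $\{0,\ldots,p-1\}$. Then $\sum_{i\in I}H_i$ does not have discrete coefficients.
\end{lem}
\begin{proof}
For each $j\geq1$ there is a $k$ such that $\varepsilon_{k+1}=\cdots=\varepsilon_{k+j-1}=0$ and $\varepsilon_{k+j}=1$. Then $h_{k+j}=h_k^{p^j}-t$. Since $|h_{k+j}|\leq\theta<|t|$, we obtain $|h_k|=|t|^{1/p^j}$. The series $\sum_{i\in I}H_i$ differs from $(\#I)\cdot H$ by an element of $K^\circ[[x]]$, and the integer $\#I$ has absolute value $1$. Hence all the numbers $|t|^{1/p^j}>1$ occur as absolute values of its coefficients.
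\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB} (ii)]
Let $\varepsilon$ be sparse. By Lemma \ref{balllem} and by spherical completeness, there is an $h\in D_\infty$. The set
\[
X\,=\,\{(x,z)\in K^{\circ\circ}\times K\,;\,P_h(x,z)=0\}
\]
is subanalytic. By Lemma \ref{splitlem}, $X^\an$ is the union of the graphs of the $H_i$ over the Berkovich open unit disc. These graphs are closed in $X^\an$, and they are pairwise disjoint since $|H_i-H_j|=1$ everywhere for $i\neq j$. So they are its connected components.

Assume that the union of the graphs indexed by a nonempty proper subset $I$ is subanalytic. Summing over the fibers of its projection to $K^{\circ\circ}$, we see that $\sum_{i\in I}H_i$ is a subanalytic function. This contradicts Proposition \ref{discprop} and Lemma \ref{sumlem}.
\end{proof}

\subsubsection{Families}\label{famsec}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Lemma \ref{balllem}, $D_\infty(\varepsilon)$ is either empty or a closed ball of radius $1$. These sets are pairwise disjoint: if two sequences first differ at the index $k$, then the corresponding values of $h_k$ differ by $\pm t$, and $|t|>\theta$. There are uncountably many sparse sequences, whereas $K$ has a countable dense subset. We may thus fix $\varepsilon$ such that $D_\infty=\emptyset$.

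For $|h|\leq\theta$ and $\theta^{-1}<|r|<1$, we set
\[
X_{h,r}\,=\,\{(x,z)\in K^2\,;\,|x|\leq|r|,\ P_h(x,z)=0\}\;,
\]
and we let $X_{h,r}$ be empty for all other $(h,r)\in K^2$. This is a subanalytic family. Let $L$ be a complete extension of $K$ which is spherically complete, and let us choose $h^*\in L$ lying in all the balls $D_n(L)$. We claim that for $(h,r)$ in the above range, $X_{h,r}^\an$ is disconnected if and only if $|h-h^*|\,|r|<1$.

Let $s=h-h^*$, and let $H\in L[[x]]$ be the series attached to $h^*$. Lemma \ref{splitlem}, applied over $L$, gives
\[
P_h(H+W)\,\equiv\,W^p-W+sx\mod pt\,L^\circ[[x]][W]\;.
\]
If $|sr|<1$, Hensel's Lemma provides $p$ roots of $P_h$ which are analytic on the disc $|x|\leq|r|$ over $L$ and whose differences have absolute value $1$. Their constant terms are the simple roots of $Z^p-Z$, so all their Taylor coefficients are determined recursively and lie in $K$. Hence $X_{h,r}^\an$ has $p$ components. If $|sr|\geq1$, the disc over $L$ contains the Gauss point of radius $|s|^{-1}$. At this point the residue $u$ of $sx$ is transcendental, the residue field is $\tilde L(u)$, and $W^p-W+u$ is irreducible over it. So this point has a single preimage. By Lemma \ref{toplem}, the covering is connected over $L$, and hence over $K$. This proves the claim.

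Let $\Omega\subseteq K^2$ be the locus of fibers with more than one component. For $\theta^{-1}<|r|<1$, the set $\Omega_r$ contains $D_n$ for large $n$, and by the claim it is an open ball of radius $|r|^{-1}$ in $K$. These balls are totally ordered by inclusion. They have no common point, since such a point would satisfy $|h-h^*|\leq1$ and would lie in $D_\infty$. If $\Omega$ were subanalytic, these would be first-order properties, and by Theorem \ref{modelthm} (i) they would hold for $\Omega(L)$. We would obtain a chain of balls in $L$ with empty intersection, contradicting spherical completeness.
\end{proof}

\section{Comparison with the discretely valued theory}\label{compsec}

Let $R$ be a complete discrete valuation ring with fraction field $k$, and let $A$ be a reduced quotient of $R\langle\xi\rangle[[\rho]]\otimes_Rk$. Then $A$ is the ring of all bounded analytic functions on the associated analytic space. This was proved by de Jong in the normal case, cf.\ \cite{dJ} 7.4.1, and by Martin and Kappen in general, cf.\ \cite{Ma2} Theorem A.8. In particular, the space is connected whenever $A$ is a domain. The quotients of the rings $S_{m,n}$, called quasi-affinoid algebras in \cite{LR}, are the analogs of these algebras over $K$. For them, both statements fail.

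\begin{cor}
Let $K$ be spherically complete of residue characteristic $p>0$. There is a domain $A$, finite free of rank $p$ over $S_{0,1}$, whose associated analytic space is the disjoint union of $p$ open discs. In particular, this space carries bounded analytic functions which do not lie in $A$.
\end{cor}
\begin{proof}
Let $\varepsilon$ be sparse, let $h\in D_\infty$, and set $A=S_{0,1}[Z]/(P_h)$. Its associated space is the covering considered in Section \ref{splitsec}. The germs of analytic functions near the boundary form a domain containing $\cR$ and the $H_i$. A proper monic factor of $P_h$ in $\cR[Z]$ would therefore be a product $\prod_{i\in I}(Z-H_i)$, and $\sum_{i\in I}H_i$ would lie in $\cR$, contrary to Lemma \ref{sumlem}. Hence $\cR[Z]/(P_h)$ is a field, and its subring $A$ is a domain. The characteristic function of a single sheet is a nontrivial idempotent, so it does not lie in $A$.
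\end{proof}

Our arguments leave two problems open.

\begin{question}
Are the connected components of a subanalytic set over $\Cp$ subanalytic?
\end{question}

\begin{question}
Let $\ell$ be a prime different from the residue characteristic. Are the groups $H^i_c(X_t^\an,\mathbb F_\ell)$ of bounded dimension in a subanalytic family with locally closed fibers? Finiteness for an individual semianalytic set is proved in \cite{Ma3}.
\end{question}

\end{document}
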